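\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathsf J}
\newcommand{\mesh}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\cor}[2]{\langle\sigma_{#1}\sigma_{#2}\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Sharpness of the phase transition for the\\ random transverse-field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the zero-temperature phase transition of the random
transverse-field Ising model on $\Z^d$, $d\ge2$, is sharp. The couplings and
fields are independent, and their laws have compact intervals of $(0,\infty)$ as
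supports. Everywhere below the threshold for spontaneous magnetization, including
the Griffiths--McCoy region, ground-state correlations decay exponentially and the
susceptibility is finite, almost surely.

The main step holds for arbitrary couplings and fields bounded away from $0$ and
$\infty$. If a system has volume and susceptibility at most $e^K$, then its
correlation length at slightly weaker coupling is at most $\exp(C\log^2K)$.
\end{abstract}

Section~\ref{sec:1} contains the statement and the tools. Section~\ref{sec:2}
treats fixed couplings. The randomness is used only in Section~\ref{sec:3}.

\paragraph{General notation.}
Fix $d\ge2$. We write $|x|$ for the sup norm on $\Z^d$ and $x\sim y$ for nearest
neighbors. Set $\Lambda_r(x)=\{y:|y-x|\le r\}$,
$\partial\Lambda_r(x)=\{y:|y-x|=r\}$ and $\Lambda_r=\Lambda_r(0)$. The $\ell^2$
operator norm of a matrix is $\|\cdot\|$. The couplings $(J_{xy})_{x\sim y}$ and
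fields $(h_x)$ always lie in a fixed compact subset of $(0,\infty)$, and the
parameter $\theta$ in a fixed bounded interval. Constants $c,C>0$ may change from
line to line. They depend only on these bounds, on $d$, and on the numbers $\ep$
and $p$ once those are fixed.

\section{The random transverse-field Ising model}\label{sec:1}

\subsection{The main result}

For a finite set $U\subset\Z^d$, consider the operator
\[
H_U=-e^{\theta}\sum_{\{x,y\}\subset U,\ x\sim y}J_{xy}\,\sigma^{(3)}_x\sigma^{(3)}_y
-e^{-\theta}\sum_{x\in U}h_x\,\sigma_x^{(1)}
\]
on $(\mathbb C^2)^{\otimes U}$, where $\sigma^{(1)},\sigma^{(3)}$ are Pauli
matrices. Let $\Omega_U$ be its ground state and $E_U$ the ground-state energy.
Define
\begin{gather*}
G_U(x,y;t)=\big(\Omega_U,\sigma_x^{(3)}e^{-|t|(H_U-E_U)}\sigma_y^{(3)}\Omega_U\big),\\
g_U(x,y)=G_U(x,y;0),\qquad \chi_U(x,y)=\int_\R G_U(x,y;t)\,dt .
\end{gather*}
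We regard $G_U(t)$, $g_U$ and $\chi_U$ as matrices, with zero entries outside $U$,
and add the subscript $\theta$ when needed. The entries are nonnegative and
increase with $U$, $\theta$, $J$ and $1/h$. We omit $U$ for the limit
$U\uparrow\Z^d$.

Now let $(J_{xy})$ and $(h_x)$ be two independent i.i.d.\ families. Let
$\langle\cdot\rangle^+_{\Lambda_L}$ be the ground state with the spins outside
$\Lambda_L$ frozen to $+1$, and set
\[
m(\theta)=\lim_{L\to\infty}\mathbb E\langle\sigma_0^{(3)}\rangle^+_{\Lambda_L},
\qquad \theta_c=\inf\{\theta:m(\theta)>0\}.
\]
Comparison with homogeneous models shows that $\theta_c$ is finite.

\begin{theorem}\label{thm:main}
Assume that the supports of the laws of $J$ and $h$ are compact intervals of
$(0,\infty)$, possibly single points. For every $\theta<\theta_c$, there exist a
deterministic $c>0$ and an almost surely finite random variable $A$ such that:
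\begin{enumerate}
\item $g(0,x)\le Ae^{-c|x|}$ for all $x\in\Z^d$.
\item $\chi(0,x)\le Ae^{-c|x|}$ for all $x\in\Z^d$. In particular, the
susceptibility $\sum_x\chi(0,x)$ is almost surely finite.
\end{enumerate}
\end{theorem}

Here is the strategy. The model is a classical Ising model on $\Z^d\times\R$ whose
couplings $\J$ are constant in time. Duminil-Copin and Tassion \cite{DT16} base
their proof of sharpness on the quantity
\begin{equation}\label{eq:phi}
\varphi_b(S)=\sum_{u\in S,\ v\notin S}\tanh(\J_{uv})\cor bu_S,\qquad b\in S .
\end{equation}
A derivative is bounded below by the mean of $\varphi$ on the complement of a
cluster, while a correlation is bounded above by $\varphi$. Their argument does
not close here. Regions of strong coupling act as single spins with very long
memory, so a set with $\varphi<1$ around one vertex says nothing about the other
vertices.

We combine the same two facts into a \emph{gluing inequality}
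(Lemma~\ref{lem:glue}). It shows that slow regions which pass correlations to
each other merge when $\theta$ is raised. The merged region is far slower than its
parts, and this gives a deterministic bound on the correlation length
(Theorem~\ref{thm:det}). For random couplings, merging would produce long-range
order, so slow regions are rare below $\theta_c$ (Proposition~\ref{prop:rare}). A
multiscale argument then makes $\varphi$ exponentially small on large cylinders.

\subsection{Comments and consequences}

\begin{description}
\item[Bibliographical comments.]
Sharpness is due to \cite{ABF87} for the homogeneous classical model, and to
Bj\"ornberg and Grimmett \cite{BG09} for the homogeneous quantum model. For the
disordered model, almost sure decay at sufficiently weak coupling and order at
strong coupling were proved in \cite{CKP91,CK91,AKN93,Kle94}. These works allow
unbounded disorder, but they are perturbative. The chain $d=1$ reduces to free
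fermions and is closely related to the McCoy--Wu model \cite{MW68}. Its critical
point is described by infinite randomness \cite{Fis92}, and the same is predicted
for $d\ge2$ \cite{MMHF00}. We know of no earlier result reaching $\theta_c$ for
the disordered model in $d\ge2$.

\item[Borrowed ideas.]
Lemma~\ref{lem:LP} adapts the surface tension bound of Lebowitz and Pfister
\cite{LP81}. Lemma~\ref{lem:glue} is a relative of the inequality conjectured by
Kozma and Nitzan \cite{KN24}, now known for random-cluster measures \cite{JLS26}.
Ours costs an increase of $\theta$, but allows the intermediate set to be wired.
The doubling in Lemma~\ref{lem:hub} resembles the snowballing of \cite{EH23}. The
removal of boundary conditions in Lemma~\ref{lem:order} is in the spirit of
\cite{Sev24}. The last section follows the general pattern of multiscale analysis,
as in \cite{CKP91,Kle94}.

\item[Two-valued disorder.]
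Suppose that each $J_{xy}$ takes two positive values, the larger with probability
$p$, and that $h$ is constant. Theorem~\ref{thm:bits} gives the conclusions of
Theorem~\ref{thm:main} at each continuity point of the monotone function
$p\mapsto\theta_c(p)$, hence for all but countably many $p$.

\item[What is not proved.]
Our estimates are almost sure. We do not obtain exponential decay of the disorder
average of $g$. We also do not treat laws whose support reaches $0$ or $\infty$.
\end{description}

\subsection{Preliminaries}

\paragraph{Space-time representation.}
Let $1/\mesh$ be a large integer. Consider the classical Ising model on
$U\times\mesh\Z$ with $\J_e=\mesh e^\theta J_{xy}$ on the horizontal edges above
$xy$, and $e^{-2\J_e}=\mesh e^{-\theta}h_x$ on the vertical edges above $x$. As
$\mesh\to0$, the correlation $\cor{(x,0)}{(y,t)}$ converges to $G_U(x,y;t)$, and
the associated FK-Ising measure $\phi$ converges to a measure on horizontal
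\emph{bridges} and vertical \emph{cuts} \cite{AKN93,BG09}. Whenever we argue with
edges, time is a long discrete circle or a discrete interval. All constants are
uniform in the mesh and in the length of the circle, and we pass to the limit
without further comment. See \cite{Gri06} for the standard properties of $\phi$.

With $\pi_e=1-e^{-2\J_e}$ and $\dot\J_e=d\J_e/d\theta$, we have
\begin{equation}\label{eq:russo}
\frac d{d\theta}\phi(E)=\sum_e\frac{2\dot\J_e}{\pi_e}\Cov(1_E,\omega_e),
\qquad 2\dot\J_e\ge\pi_e\ge\tanh\J_e .
\end{equation}
Let $g^N_U(x,y)$ be the correlation of $(x,0)$ and $(y,0)$ in $U\times[-N,N]$ with
free boundary conditions. For sets $A,B$ of space-time points, let $[A,B]$ be the
correlation of the two spins obtained by contracting $A$ and $B$. Thus
$[A,b]=\langle\sigma_b\mid\sigma\equiv1\text{ on }A\rangle$ and
$\phi(A\leftrightarrow B)\le[A,B]$.

\paragraph{Correlation inequalities.}
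The following hold for every finite Ising ferromagnet.
\begin{itemize}
\item \emph{Griffiths.} Correlations increase with the couplings, and
$\cor ab\ge\cor au\cor ub$.
\item \emph{Simon--Lieb} \cite{Sim80,Lie80}, in the form given by the proof of
\cite[Lemma 2.7]{DT16}. For $a\in S$,
\begin{equation}\label{eq:SL}
\cor ab\le\cor ab_S+\sum_{u\in S,\ v\notin S}\tanh(\J_{uv})\cor au_S\cor vb ,
\end{equation}
where the first term is zero if $b\notin S$.
\item \emph{Ginibre--Lebowitz} \cite{Leb77}. With a semicolon denoting covariance,
\begin{equation}\label{eq:GL}
\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle\ge
\big|\cor au\cor vb-\cor av\cor ub\big| .
\end{equation}
\item \emph{Aizenman--Graham} \cite{AG83}, with two coinciding points. See also
\cite[Chapter 12]{FFS92}, and \cite[Section 3]{Bjo13} for continuous time.
\begin{equation}\label{eq:AG}
\begin{split}
2\cor aw\cor wb\le{}&\sum_{u,v}\tanh(\J_{uv})
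\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle\cor vw^2\\
&+\cor ab\big(\cor aw^2+\cor bw^2\big).
\end{split}
\end{equation}
\item \emph{GHS} \cite{GHS70}. The mixed second derivatives of
$\langle\sigma_b\rangle$ in a nonnegative field are nonpositive. Hence
$A\mapsto[A,b]$ is submodular, and $[A,B]$ is subadditive in each argument.
\item \emph{Ding--Song--Sun} \cite[Theorem 1.1]{DSS23}. In any external field $f$,
of any signs,
\begin{equation}\label{eq:DSS}
\langle\sigma_b\mid\sigma\equiv1\text{ on }A\rangle_f-
\langle\sigma_b\mid\sigma\equiv-1\text{ on }A\rangle_f\le2[A,b].
\end{equation}
\end{itemize}
Our couplings are invariant under time reflections, so the
Messager--Miracle-Sol\'e inequality \cite{MM77} gives $G_U(x,y;t)\le g_U(x,y)$.
Applied after enlarging the slab to make it symmetric about $(t+t')/2$, it also
gives
\begin{equation}\label{eq:MMS}
\cor{(x,t)}{(y,t')}_{U\times[-N,N]}\le g_U^{3N}(x,y).
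\end{equation}

\paragraph{Decay in time.}
The spectral theorem gives $G_U(t)=\sum_je^{-\Delta_j|t|}P_j$, with distinct
$\Delta_j>0$ and nonzero positive semidefinite matrices $P_j$. Let
$\Delta_U=\Delta_1$ be the smallest exponent. Inequality \eqref{eq:SL} for a
half-space gives $G_U(t+s)\le G_U(t)G_U(s)$ entrywise, for $s,t\ge0$. Hence
$\|G_U(t)\|\ge\lim_n\|G_U(nt)\|^{1/n}=e^{-\Delta_Ut}$, and so $\|P_1\|\ge1$. We
obtain
\begin{equation}\label{eq:gap}
G_U(x,y;t)\le e^{-\Delta_U|t|}\le\|G_U(t)\|,\qquad
\frac2{\Delta_U}\le\|\chi_U\|\le\frac{2|U|}{\Delta_U}.
\end{equation}
If $\|\chi_U\|\le T$, it follows that, entrywise,
\begin{equation}\label{eq:conv}
c\,g_U\le\chi_U\le T g_U\log(e/g_U),\qquad g_U\le g_U^N+2|U|e^{-2N/T}.
\end{equation}
The first bound comes from Griffiths' inequality. The second comes from
integrating $\min\{g_U,e^{-2|t|/T}\}$, and the third is \eqref{eq:SL} for the
slab. Finally, \eqref{eq:SL} for a cylinder gives, when $|x-y|>r$,
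\begin{equation}\label{eq:step}
g_U(x,y)\le\Big(C\sum_{z\in\partial\Lambda_r(x)}\chi_{U\cap\Lambda_r(x)}(x,z)\Big)
\max_{|x'-x|\le r+1}g_U(x',y).
\end{equation}
The factor in parentheses is an upper bound for $\varphi$ on that cylinder.

\begin{lemma}[Removing columns]\label{lem:remove}
Let $N\ge1$, $k\ge2$, and $W\subset U$ with $|W|\le k$.
\begin{enumerate}
\item[(i)] For $w,w'\in W$, set $q(w,w')=1$ if $w\sim w'$, and otherwise
$q(w,w')=\max_{v\sim w,\,v'\sim w'}g^{3N}_{U\setminus W}(v,v')$. For $x,y\in W$
there are distinct $x=w_0,\dots,w_j=y$ in $W$ such that
\[
g^N_U(x,y)\le\prod_{i=1}^jCkN^2q(w_{i-1},w_i).
\]
\item[(ii)] If $0\le\mu\le a$ and $g_{U\setminus W}(u,v)\le e^{a-\mu|u-v|}$ for all
$u,v$, then for all $x,y$,
\[
g_U^N(x,y)\le\exp\big(Ck(a+\log(kN))-\mu|x-y|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $(U\setminus W)\cup\{y\}\subset U'\subset U$, put
$F_{U'}(v)=\sup_t\cor{(v,t)}{(y,0)}_{U'\times[-N,N]}$. Let $w\in W\cap U'$ be
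different from $y$. Applying \eqref{eq:SL} from $(y,0)$ to the slab over
$U'\setminus\{w\}$ gives $F_{U'}(w)\le CNF_{U'\setminus\{w\}}(v)$ for some
$v\sim w$. If $v\notin W$, apply \eqref{eq:SL} again, from the column of $v$ to the
slab over $U\setminus W$, and use \eqref{eq:MMS}. In both cases,
\[
F_{U'}(w)\le CkN^2q(w,w')F_{U'\setminus\{w\}}(w')
\quad\text{for some }w'\in (W\cap U')\setminus\{w\}.
\]
Iterating until $y$ is reached proves (i). For (ii), add $x$ and $y$ to $W$ and
note that $q(w,w')\le e^{3a-\mu|w-w'|}$.
\end{proof}

\begin{lemma}[Sharp thresholds]\label{lem:thr}
Work in $U\times\R$, or in a free slab with integer ends. Let $E$ be an increasing
event determined by the connections between points with integer times, and let
$f(\theta)=\phi_\theta(E)$.
\begin{enumerate}
\item[(i)] We have $f'\ge cf(1-f)\log\frac c{1-f}$.
\item[(ii)] In $U\times\R$, if $E$ is the union of $n$ consecutive integer time
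translates of one event, then $f'\ge cf(1-f)\log(cn)$.
\end{enumerate}
The bound in (ii) also holds for a Bernoulli product measure with parameter $p$
bounded away from $0$ and $1$. In that case $f'=df/dp$, and $E$ is a union of $n$
consecutive translates, along an axis, of a local increasing event.
\end{lemma}

\begin{proof}
We follow Graham and Grimmett \cite{GG06}, but group the edges to get constants
independent of the mesh. A \emph{cell} $B$ is the set of vertical edges in
$\{x\}\times[j,j+1]$, or the set of horizontal edges above $xy$ with times in
$[j,j+1)$, where $j\in\Z$. Define events $B^\pm$ as follows.
\begin{itemize}
\item If $B$ is vertical, $B^+$ says that all its edges are open. The event $B^-$
says that one of them is closed, and that all horizontal edges touching
$\{x\}\times(j,j+1)$ are closed.
\item If $B$ is horizontal, $B^-$ says that all its edges are closed. The event
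$B^+$ says that one of them is open, and that the two vertical cells on its sides
are entirely open.
\end{itemize}
These events have probability at least $c$. Conditioning on $B^+$ (or $B^-$) has
the same effect on $E$ as opening (or closing) all the edges on which that event
depends. Put $I_B=\phi(E|B^+)-\phi(E|B^-)$.

Let $\Sigma$ be the number of open edges among those on which $B^+$ or $B^-$
depends. The functions $\Sigma-1_{B^+}$ and $\Sigma+1_{B^-}$ are increasing, so FKG
gives $I_B\le C\Cov(1_E,\Sigma)$. By \eqref{eq:russo}, $f'\ge c\sum_BI_B$.

Sample $\omega$ edge by edge, one cell after another, as an increasing function of
independent uniform variables. Treat the variables of each cell as one coordinate
of a product space. The influence of the coordinate $B$ on $E$ is at most the mean
of
\[
\phi(E\mid\text{earlier cells},\ B\text{ all open})
-\phi(E\mid\text{earlier cells},\ B\text{ all closed}),
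\]
which is at most $I_B$ by FKG. The influence theorem for product spaces
\cite{BKKKL92,GJN16} therefore gives
\[
\sum_BI_B\ge cf(1-f)\log(1/I),\qquad I=\max_BI_B .
\]
Since $I\le C(1-f)$, this proves (i).

For (ii), write $E=E_1\cup\dots\cup E_n$, where $E_j$ is the $j$-th translate. The
event $E_1\setminus(E_2\cup\dots\cup E_{n+1})$ has $n$ disjoint translates, so its
probability is at most $1/n$. Thus $E$ and its $j$-th translate differ with
probability at most $2j/n$, and translating $B$ by $j$ changes $I_B$ by at most
$Cj/n$. If $I\ge n^{-1/3}$, this gives $\sum_BI_B\ge cnI^2\ge cn^{1/3}$. Otherwise
the previous display applies. For a product measure, use single bits as cells and
Russo's formula.
\end{proof}

\section{Fixed couplings}\label{sec:2}

\subsection{The main result}

\begin{theorem}\label{thm:det}
For every $\ep\in(0,1]$ there is $C$ with the following property. If $K\ge C$ and
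$V\subset\Z^d$ satisfies $|V|\le e^K$ and $\|\chi_{V,\theta+\ep}\|\le e^K$, then
\[
g_{V,\theta}(x,y)\le e^{-K^2}\qquad\text{whenever }|x-y|\ge\exp(C\log^2K).
\]
\end{theorem}

For comparison, the Simon--Lieb inequality alone gives a correlation length of
order $e^K$.

\subsection{Gluing and merging}

We first show that a large correlated set becomes exponentially slow when $\theta$
is raised.

\begin{lemma}\label{lem:LP}
For $\eta\in(0,1]$, we have
$\|\chi_{U,\theta+\eta}\|\ge c\exp(\eta\|g_{U,\theta}\|)$.
\end{lemma}

\begin{proof}
In $\frac d{d\theta}\chi_U(x,y)$, keep only the vertical edges, for which
$\dot\J_e=\frac12$. Apply \eqref{eq:GL} with $a=(x,s)$ and $b=(y,0)$, and move the
integral over $s$ inside the absolute value. Invariance in time gives
\[
\frac d{d\theta}\chi_U(x,y)\ge\frac12\sum_u\chi_U(x,u)
\sum_{t\in\mesh\Z}|G_U(u,y;t+\mesh)-G_U(u,y;t)|\ge(\chi_Ug_U)(x,y).
\]
Let $\psi\ge0$ be a unit eigenvector of $g_{U,\theta}$ for the eigenvalue
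$\|g_{U,\theta}\|$. Then $(\psi,\chi_U\psi)\ge c$, and its logarithmic derivative on
$[\theta,\theta+\eta]$ is at least $\|g_{U,\theta}\|$.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $a$ be a point, $A$ a set, and $b$ a point or a contracted set. If
$\cor av_\theta\ge\delta$ for all $v\in A$, then for $\eta\in(0,1]$,
\[
\cor ab_{\theta+\eta}\ge c\,\eta\,\delta\,[A,b]_\theta .
\]
\end{lemma}

\begin{proof}
Let $f=\phi(a\leftrightarrow b)$ and let $\mathcal C$ be the cluster of $a$. Given
the other edges, $e$ is open with probability at least $\pi_e/2$. Together with
FKG, this shows that
$\Cov(1_{a\leftrightarrow b},\omega_e)\ge\frac{\pi_e}2\,\phi(e\text{ is closed and pivotal})$.
Given $\mathcal C$, the configuration on $\mathcal C^c$ has the free FK law. By
\eqref{eq:russo} and \eqref{eq:phi},
\[
f'\ge\tfrac12\,\phi\big[1_{b\notin\mathcal C}\,\varphi_b(\mathcal C^c)\big].
\]
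Inequality \eqref{eq:SL}, in the graph where $\mathcal C$ is contracted, gives
$\varphi_b(\mathcal C^c)\ge[\mathcal C,b]\ge[\mathcal C\cap A,b]$. Order the points
of $A$. By submodularity,
\[
[\mathcal C\cap A,b]\ge\sum_{v\in A}1_{v\in\mathcal C}
\big([A_{\le v},b]-[A_{<v},b]\big),
\]
and the right side has mean at least $\delta[A,b]$. Hence
$f'\ge\frac12(\delta[A,b]_\theta-f)$ on $[\theta,\theta+\eta]$. Integrating
completes the proof.
\end{proof}

Let $\beta\ge2$ and $\delta\le\frac12$. Call $w$ a \emph{$(\beta,\delta)$-hub} of
$U$ at $\theta$ if $G_{U,\theta}(w,w;\beta)\ge\delta$. The same bound then holds at
all shorter times, in all larger sets, and at all larger parameters.

\begin{lemma}[Merging]\label{lem:hub}
Let $\eta\in(0,1]$, and let $w,w',w_0,\dots,w_n$ be $(\beta,\delta)$-hubs of $U$ at
$\theta$. All correlations below are taken in $U\times\R$.
\begin{enumerate}
\item[(i)] For intervals $I,I'$ of length at most $\beta$,
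\[
g_{\theta+\eta}(w,w')\ge c(\eta\delta)^2\,[\{w\}\times I,\{w'\}\times I']_\theta .
\]
\item[(ii)] We have
$g_{\theta+\eta}(w,w')\ge c(\eta\delta)^2\min\{1,\beta^{c\eta}g_\theta(w,w')\}$.
\item[(iii)] Suppose that $g_\theta(w_{i-1},w_i)\ge\delta^3$ for all $i$, and that
\[
C\log(2n)\Big(\sqrt\delta+\frac{\log(1/\delta)}{\log\beta}\Big)\le\eta .
\]
Then $g_{\theta+\eta}(w_0,w_n)\ge\delta^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:glue} twice with increment $\eta/2$, each time
replacing one segment by one of its points. Then use $G(w,w';t)\le g(w,w')$.

For (ii), let $E$ be the event that $(w,j)\leftrightarrow(w',j)$ for some integer
$1\le j\le\beta$. Then $\phi_\theta(E)\ge g_\theta(w,w')$. Integrating
Lemma~\ref{lem:thr}(ii) gives
\[
c\min\{1,\beta^{c\eta}g_\theta(w,w')\}\le\phi_{\theta+\eta/2}(E)
\le[\{w\}\times[0,\beta],\{w'\}\times[0,\beta]]_{\theta+\eta/2}.
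\]
Now apply (i) with increment $\eta/2$.

For (iii), put $\eta'=\eta/\lceil\log_2(2n)\rceil$. The hypothesis ensures that
$c(\eta'\delta)^2\ge\delta^3$ and $\beta^{c\eta'}\ge\delta^{-6}$. Suppose that
$g(w_i,w_j)\ge\delta^3$ whenever $|i-j|\le k$. By Griffiths' inequality,
$g(w_i,w_j)\ge\delta^6$ whenever $|i-j|\le2k$. By (ii), raising the parameter by
$\eta'$ improves this bound to $\delta^3$. Repeat until $k\ge n$.
\end{proof}

The last lemma is a Simon--Lieb inequality in which a whole column counts as one
vertex, however long it is.

\begin{lemma}\label{lem:block}
Let $A,W_1,\dots,W_n,\{b\}$ be disjoint. Let $[A,b]_{\setminus W}$ be computed in the
graph from which all the $W_i$ are removed. Then
\[
[A,b]\le[A,b]_{\setminus W}+\sum_i[A,W_i]\,[W_i,b].
\]
\end{lemma}

\begin{proof}
By induction and Griffiths' inequality, it suffices to treat a single set $W$. Let
$\nu^\pm$ be the law of the spins in $W$ when $A$ is frozen to $\pm1$. Let $F^\pm$ be
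the corresponding conditional mean of $\sigma_b$ given these spins. Then
\[
2[A,b]=\nu^-(F^+-F^-)+(\nu^+-\nu^-)(F^+).
\]
Frozen spins act as an external field on the rest of the graph. So \eqref{eq:DSS}
gives $F^+-F^-\le2[A,b]_{\setminus W}$. It also shows that the increasing function
$F^+$ has oscillation at most $2[W,b]$. Flipping the FK cluster of $A$ couples
$\nu^+$ and $\nu^-$ so that they agree unless $A\leftrightarrow W$. Their total
variation distance is therefore at most $[A,W]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}

We may take $K$ to be a large integer. Put $\theta_i=\theta+i\ep/5$. Quantities
with no parameter shown are taken at $\theta$. By Lemma~\ref{lem:LP},
\begin{equation}\label{eq:norm}
\|g_{V,\theta_4}\|\le CK .
\end{equation}
Let $R(\tau)$ be the least integer $R\ge1$ such that $g_U(x,y)\le e^{-K^2}$
whenever $U\subset V$, $\|\chi_U\|\le\tau$ and $|x-y|\ge R$.

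\begin{lemma}\label{lem:rec}
There are constants $\gamma\in(0,1)$ and $C_0$ such that
$R(\tau^{1+\gamma})\le K^{15}R(\tau)$ for $\tau_0\le\tau\le e^K$, where
$\tau_0=\exp(C_0\log^2K)$.
\end{lemma}

We first deduce the theorem. Let $\|\chi_U\|\le\tau_0$. Summing \eqref{eq:SL} over
the cylinders around $x$ of radius less than $|x-y|$ gives
\[
|x-y|\,\chi_U(x,y)\le C\sum_{u\sim v}\chi_U(x,u)\chi_U(v,y).
\]
The norm $F(\alpha)$ of the matrix $(e^{\alpha|x-y|}\chi_U(x,y))$ thus satisfies
$F'\le CF^2$ for $0\le\alpha\le1$. Hence $F(c/\tau_0)\le2\tau_0$, and
\eqref{eq:conv} gives $R(\tau_0)\le C\tau_0K^2$. After at most $C\log K$
applications of Lemma~\ref{lem:rec}, we obtain $R(e^K)\le\exp(C\log^2K)$. This is
the theorem.

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Let $3\gamma\in(0,1)$ be at most the exponent $c\eta$ of Lemma~\ref{lem:hub}(ii)
for $\eta=\ep/5$. Fix $U\subset V$ with $\|\chi_U\|\le\tau^{1+\gamma}$, and set
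\[
\delta=K^{-3},\quad\beta=\delta\tau,\quad N=K^3\tau^{1+\gamma},\quad
R=R(\tau),\quad R'=K^{12}R.
\]
Let $\mathcal H$ be the set of vertices of $U$ that are $(\beta,\delta)$-hubs of $V$
at $\theta_1$, and let $U_0=U\setminus\mathcal H$.

\medskip\noindent\emph{Claim 1: We have $\|\chi_{U_0}\|\le\tau$, and for all $u,v$,}
\begin{equation}\label{eq:medium}
g_{U_0}(u,v)\le\exp\big(K^2-K^2|u-v|/(6R)\big).
\end{equation}

Suppose that $\|\chi_{U_0}\|>\tau$, and work in $U_0$ at a parameter in
$[\theta,\theta_1]$. Since $U_0$ has no hub,
$G(v,v;t)\le\delta e^{-\Delta(t-\beta)}$ for $t\ge\beta$. So \eqref{eq:gap} gives
$\chi(v,v)\le2\beta+2\delta/\Delta\le3\delta\|\chi\|$. As quadratic forms,
$G(t)^2\le\|g\|\,G(t)$. By \eqref{eq:norm},
\[
B:=\max_v\int_\R\sum_wG(v,w;t)^2dt\le CK\delta\|\chi\|.
\]
Integrate \eqref{eq:AG} over $w$ and over the time of $a$. Since
$\tanh\J_e\le2\dot\J_e$, the matrix square of $\chi$ satisfies
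$\chi^2\le CB(\frac d{d\theta}\chi+\chi)$ entrywise. Testing against a nonnegative
top eigenvector gives
\[
\frac d{d\theta}\log\|\chi\|\ge\frac{c\|\chi\|}B-1\ge cK^2-1
\]
almost everywhere on $[\theta,\theta_1]$. This contradicts
$\|\chi_{V,\theta_1}\|\le e^K$, so $\|\chi_{U_0}\|\le\tau$.

By the definition of $R$ and \eqref{eq:conv}, the factor in \eqref{eq:step} for
$U_0$ and $r=R$ is at most $e^{-K^2/3}$. Iterating gives \eqref{eq:medium}.

\medskip
Join $w,w'\in\mathcal H$ by an edge if $g_{V,\theta_2}(w,w')\ge\beta^{-3\gamma}$.

\medskip\noindent\emph{Claim 2: Each component of this graph has fewer than $K^{11}$
vertices.}

\smallskip
Lemma~\ref{lem:hub}(ii) gives, for all $w,w'\in\mathcal H$,
\begin{equation}\label{eq:boost}
g_{V,\theta_3}(w,w')\ge K^{-7}\min\{1,\beta^{3\gamma}g_{V,\theta_2}(w,w')\}.
\end{equation}
Along an edge this is at least $\delta^3$. If $C_0$ is large,
Lemma~\ref{lem:hub}(iii) applies to chains of length $K^{11}$ with $\eta=\ep/5$. In a
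connected set of $K^{11}$ hubs, all pairs would then satisfy
$g_{V,\theta_4}\ge K^{-9}$. This gives $\|g_{V,\theta_4}\|\ge K^2$, contradicting
\eqref{eq:norm}.

\medskip
From now on, brackets are computed in $U\times[-N,N]$ at $\theta$, and
$\bar w=\{w\}\times[-N,N]$. Define a matrix $Q$ on $\mathcal H$ by
$Q(w,w')=[\bar w,\bar w']$ if $w,w'$ lie in different components and
$|w-w'|\le R'$, and $Q(w,w')=0$ otherwise.

\medskip\noindent\emph{Claim 3: We have $\|Q\|\le1/e$.}

\smallskip
Cover each column by at most $3N/\beta=3K^6\tau^\gamma$ segments of length $\beta$.
Subadditivity, Lemma~\ref{lem:hub}(i) and \eqref{eq:boost} give, for $w,w'$ in
different components,
\[
Q(w,w')\le CK^{18}\tau^{2\gamma}g_{V,\theta_2}(w,w')
\le CK^{25}\tau^{2\gamma}\beta^{-3\gamma}g_{V,\theta_3}(w,w').
\]
By \eqref{eq:norm}, $\|Q\|\le CK^{29}\tau_0^{-\gamma}\le1/e$.

\medskip
Fix $y\in U$, put $b=(y,0)$, and let $F(v)=[\bar v,b]$. Let $\mathcal H(v)$ be the
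set of hubs in $\Lambda_{R'}(v)$, excluding the component of $v$ if $v$ is a hub.

\medskip\noindent\emph{Claim 4: If $v\in U$ and $|v-y|>R'$, then}
\[
F(v)\le e^{-2K^2}+\sum_{w\in\mathcal H(v)}[\bar v,\bar w]\,F(w).
\]

By Lemma~\ref{lem:block}, it suffices to bound $[\bar v,b]$ after removing the
columns over $\mathcal H(v)$. Let
$U'=(U\cap\Lambda_{R'}(v))\setminus\mathcal H(v)$. Apply \eqref{eq:SL} from $b$ to
the complement of $\bar v$, and then from a neighboring column of $\bar v$ to the
slab over $U'$. With \eqref{eq:MMS}, this gives the bound
\[
CN^2|V|\max_{v'\sim v,\ z\in\partial\Lambda_{R'}(v)}g^{3N}_{U'}(v',z).
\]
By Claim 2, $U'$ contains at most $K^{11}$ hubs. Since $N\le e^{3K}$,
Lemma~\ref{lem:remove}(ii) and \eqref{eq:medium} bound the last display by
$\exp(CK^{13}-K^{14}/7)\le e^{-2K^2}$.

\medskip
To conclude, let $|x-y|\ge K^{15}R$ and $j=2K^2$. Starting from
$w\in\mathcal H(x)$, Claim 4 can be iterated $j$ times. By Claim 3,
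\[
F(w)\le e^{-2K^2}\sum_{0\le i<j}(Q^i\mathbf 1)(w)+(Q^j\mathbf 1)(w)
\le3|V|^{1/2}e^{-2K^2}.
\]
Claim 4 at $x$ now gives $g_U^N(x,y)\le F(x)\le4|V|^{3/2}e^{-2K^2}$. By
\eqref{eq:conv}, replacing $g_U^N$ by $g_U$ adds at most $2|V|e^{-2K^3}$. Hence
$g_U(x,y)\le e^{-K^2}$.
\end{proof}

\section{Random couplings}\label{sec:3}

\subsection{Reduction to Bernoulli variables}

In a \emph{bit model}, every edge and every vertex carries a fixed finite number of
bits. Under $\PP_p$ the bits are independent and equal to $1$ with probability $p$.
Each $J_{xy}$ is a fixed positive increasing function of the bits of $xy$, and each
$1/h_x$ is a fixed positive increasing function of the bits of $x$. We write
$m(\theta,p)$ for the magnetization.

\begin{theorem}\label{thm:bits}
In a bit model, let $0<p<p+2\ep<1$ and assume that $m(\theta+5\ep,p+2\ep)=0$. Then
Items 1 and 2 of Theorem~\ref{thm:main} hold at $\theta$ under $\PP_p$.
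\end{theorem}

Let us deduce Theorem~\ref{thm:main}. Since the supports are intervals, $\log J$ and
$\log(1/h)$ are continuous nondecreasing functions of uniform variables
$\xi\in[0,1]$. Put $\eta=(\theta_c-\theta)/10$. Choose $n$ so that both functions
vary by at most $\eta$ on intervals of length $2^{-n}$. Keeping the first $n$ binary
digits of each $\xi$ defines a bit model with $p=\frac12$. Its correlations at
$\theta+\eta$ dominate the original ones at $\theta$.

Take $\ep\le\eta$ with $2n\ep<2^{-n}$. Replacing $p$ by $p+2\ep$ changes the law of
the truncated variable by less than $2^{-n}$ in total variation. That variable is
then stochastically dominated by $\min\{\xi+2^{-n},1\}$. So the bit model at
$(\theta+\eta+5\ep,p+2\ep)$ is dominated by the original model at
$\theta+7\eta<\theta_c$, and Theorem~\ref{thm:bits} applies at $\theta+\eta$.

\medskip
For the rest of the paper, we work under the hypotheses of Theorem~\ref{thm:bits}.
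We now write $\theta_i=\theta+i\ep$ and $p_i=p+i\ep$. Parameters that are not shown
are $\theta$ and $p$. Let $\mathbf D_r(a,N)$ be the statement
\[
\PP_p\big(\exists z\in\partial\Lambda_r:\ g^N_{\Lambda_r}(0,z)\ge e^{-a}\big)
<e^{-\log^2r}.
\]
It remains true when $a$ or $N$ is decreased. The cost of crossing scale $r$ is
\[
s(r)=\min\{s\in\mathbb N:\ s\ge\log^2r\text{ and }\mathbf D_r(s,e^s)\text{ fails}\}.
\]
By Griffiths' inequality, $\mathbf D_r(a,N)$ with $N\ge1$ forces $a\le Cr$. In
particular, $s(r)\le Cr$. We also set $T(r)=\exp(s(r)\log^5r)$.

\subsection{Slow regions are rare}

\begin{proposition}\label{prop:rare}
There is $\kappa\in(0,1)$ such that the following hold for all large $r$, with
$L=\lfloor r^{1+\kappa}\rfloor$.
\begin{enumerate}
\item[(i)] We have $\PP_{p_1}(\|\chi_{\Lambda_L,\theta_1}\|>T(r))\le r^{-\kappa}$.
\item[(ii)] With $\PP_p$-probability at least $1-e^{-\log^3r}$, there is a set $W$
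with $|W|\le\log^4r$ and $\|\chi_{\Lambda_L\setminus W,\theta_1}\|\le T(r)$.
\end{enumerate}
\end{proposition}

The proof uses three lemmas. The first is an application of Marton's coupling method
\cite{Mar96}.

\begin{lemma}\label{lem:marton}
Let $E,E'$ be events on a finite set of bits. Suppose that for all $\xi\in E$ and
$\xi'\in E'$, at least $k$ bits satisfy $\xi_i>\xi_i'$. Then
$\PP_p(E)\PP_{p_1}(E')\le e^{-4\ep k}$.
\end{lemma}

\begin{proof}
Sample $\PP_p(\cdot|E)$ and $\PP_{p_1}(\cdot|E')$ bit by bit, using common uniform
variables. Let $q_i,q_i'$ be the conditional probabilities of a $1$ at step $i$.
Since $(x-\ep/2)_+\le x^2/(2\ep)$,
\[
k\le\sum_i\mathbb E(q_i-q_i')_+\le\frac1{2\ep}\sum_i
\mathbb E\big[(q_i-p)^2+(q_i'-p_1)^2\big].
\]
By Pinsker's inequality and the chain rule for entropy, the last sum is at most
$-\frac12\log(\PP_p(E)\PP_{p_1}(E'))$.
\end{proof}

\begin{lemma}\label{lem:link}
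For large $r$, with $\PP_{p_1}$-probability at least $1-e^{-\log^2r}$,
\[
g_{\Lambda_{3r}}(x,y)\ge\exp(-s(r)\log^3r)\qquad\text{for all }x,y\in\Lambda_{2r}.
\]
\end{lemma}

\begin{proof}
Put $s=s(r)$ and $N=e^s$, and let $1\le n\le r$. On the event appearing in
$\mathbf D_r(s,N)$, inequalities \eqref{eq:SL} and \eqref{eq:MMS} produce
$z\in\partial\Lambda_n$ with $g^{3N}_{\Lambda_r}(0,z)\ge e^{-3s}$. By a union bound
and symmetry, some fixed $z$ with $z_1=n$ has this property with
$\PP_p$-probability at least $e^{-2\log^2r}$. Reflect in the hyperplane $\{x_1=n\}$,
and use the inequalities of Harris and Griffiths. We find that
\[
\PP_p\big(g^{3N}_{\Lambda_r\cup\Lambda_r(2ne_1)}(0,2ne_1)\ge e^{-6s}\big)
\ge e^{-4\log^2r}.
\]
Any $x,y\in\Lambda_{2r}$ are joined inside $\Lambda_{2r}$ by at most $2d$ such steps
along the axes and $d$ unit steps. So the event
$E=\{g^{3N}_{\Lambda_{3r}}(x,y)\ge e^{-Cs}\}$ satisfies $\PP_p(E)\ge e^{-C\log^2r}$.

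By Lemma~\ref{lem:marton}, with $\PP_{p_1}$-probability at least $1-e^{-2\log^2r}$,
the environment dominates some $\xi\in E$ except on $C\log^2r$ bits. Let $W$ consist
of $x$, $y$, and the vertices and edge endpoints carrying these bits.
Lemma~\ref{lem:remove}(i), applied to $\xi$, gives a chain from $x$ to $y$ with
$\prod_iq(w_{i-1},w_i)\ge e^{-Cs\log^2r}$. The quantities $q$ do not involve the
exceptional bits, so they are at least as large in the actual environment. There,
Griffiths' inequality gives
$g_{\Lambda_{3r}}(x,y)\ge\prod_ic\,q(w_{i-1},w_i)\ge e^{-Cs\log^2r}$. A union bound
over $x,y$ finishes the proof.
\end{proof}

\begin{lemma}[A criterion for order]\label{lem:order}
For all large $L$, the probability
$\PP_{p_2}(\|\chi_{\Lambda_L,\theta_4}\|\ge\exp(L^{3/2}))$ is at most the critical
parameter of site percolation on $\Z^2$.
\end{lemma}

\begin{proof}
Suppose not, and tile $\Z^d$ by disjoint translates of $\Lambda_L$. Almost surely
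there is an infinite path of adjacent boxes $\Lambda$ with
$\|\chi_{\Lambda,\theta_4}\|\ge\exp(L^{3/2})$. We build an unbounded FK cluster above
this path at $\theta_5$, which contradicts $m(\theta_5,p_2)=0$.

Put $n=\lceil\exp(L^{1.1})\rceil$ and $N=n\lceil\exp(L^{1.2})\rceil$. Say that a time
interval is \emph{crossed} in $\Lambda$ if an open path above $\Lambda$ joins its two
ends.

\medskip\noindent\emph{Step 1: wired crossings.}
Let $\phi^0$ be the free measure on $\Lambda\times[0,N]$, and $\phi^1$ the measure
with each end contracted separately. Let $\rho$ be the $\phi^1_{\theta_4}$-probability
that $[0,N]$ is crossed. Contracting the slices at all multiples of $N$ gives
$G_\Lambda(x,y;jN)\le\rho^j$ for all $j$. By \eqref{eq:gap},
$\rho\ge e^{-\Delta_\Lambda N}\ge1-1/N$.

\medskip\noindent\emph{Step 2: free crossings.}
The two FK partition functions satisfy $|\log(Z^1/Z^0)|\le2|\Lambda|$. By
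\eqref{eq:russo},
\[
\frac d{d\theta}\log\frac{Z^1}{Z^0}\ge\sum_e\big(\phi^1[\omega_e]-\phi^0[\omega_e]\big).
\]
So at some parameter in $[\theta_4,\theta_4+\ep/3]$, a monotone coupling of $\phi^0$
and $\phi^1$ has at most $C|\Lambda|$ disagreements on average. Some interval of
length $3n$ then contains a disagreement with probability at most $C|\Lambda|n/N$.

Now take the free measure on $\Lambda\times[-N,N]$. By Step 1, translation and
monotonicity, at $\theta_4+\ep/3$ the interval $[0,3n]$ fails to be crossed with
probability at most $C|\Lambda|n/N=N^{-1+o(1)}$. By Lemma~\ref{lem:thr}(i), this
probability is at most $1/N$ at $\theta'=\theta_4+2\ep/3$.

\medskip\noindent\emph{Step 3: renormalization.}
Sample the free infinite-volume measure at $\theta'$. For $\Lambda$ on the path and
$i\in\Z$, call the block $(\Lambda,i)$ \emph{open} if:
\begin{itemize}
\item every interval $[jn,(j+3)n]$ with $iN\le jn\le(i+1)N$ is crossed in $\Lambda$;
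\item every set $\Lambda\times[t,t+1]$ with integer $t\in[iN,(i+2)N)$ contains at
most $L^{2d}$ cuts.
\end{itemize}
Condition on the configuration outside $\Lambda\times[(i-1)N,(i+2)N]$. By Step 2, the
first property fails with probability at most $2/n$. The cuts are dominated by a
Poisson process of bounded rate, so the second fails with probability $o(1)$. By
\cite{LSS97}, the open blocks dominate a Bernoulli site percolation of density
$1-o(1)$ on $\mathbb N\times\Z$.

Add independent bridges at a small rate $c$. The result is dominated by the measure
at $\theta_5$, as one sees by treating the increase of each horizontal coupling as a
parallel edge. Before adding the bridges, choose one crossing for each interval
listed in an open block.

Consider two chosen crossings, in equal or consecutive boxes, whose intervals share
at least $n$ unit intervals. Each unit interval contains a subinterval of length
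$cL^{-2d}$ with no cut in either box. During it, at most $CL$ new bridges suffice to
join the two crossings, and this has probability at least $e^{-CL\log L}$. The
crossings thus remain unjoined with probability at most
$\exp(-ne^{-CL\log L})\le N^{-2}$.

Each block is involved in at most $CN$ such pairs, and the joining events have bounded
range in the lattice of blocks. By \cite{LSS97} again, the open blocks for which all
these pairs are joined still dominate a percolation of density $1-o(1)$. This gives
an FK cluster that is unbounded in space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rare}]
Item (ii) follows from (i) and Lemma~\ref{lem:marton}. Take
$E'=\{\|\chi_{\Lambda_L,\theta_1}\|\le T(r)\}$, let $E$ be the event that no suitable
$W$ exists, and let $k=\frac12\log^4r$.

Suppose that (i) fails for some large $r$. Put $\beta=T(r)^{1/2}$ and
$\delta=L^{-2d}$. Call $x$ \emph{slow} if it is a $(\beta,\delta)$-hub of
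$\Lambda_{2L}(x)$ at $\theta_1$. If $\|\chi_{\Lambda_L,\theta_1}\|>T(r)$, then
\eqref{eq:gap} gives $\Delta_{\Lambda_L}\le1/\beta$ and
$\operatorname{tr}G_{\Lambda_L}(\beta)\ge1/e$. So $\Lambda_L$ contains a slow vertex.

By a union bound, $\Lambda_r$ contains a slow vertex with $\PP_{p_1}$-probability at
least $cr^{-\kappa(d+1)}$. This event is a union of $2r+1$ consecutive translates of
an increasing event. By Lemma~\ref{lem:thr}, its complement has
$\PP_{p_2}$-probability at most $Cr^{\kappa(d+1)-c\ep}$, where $c$ does not depend on
$\kappa$. We fix $\kappa$ so small that this is at most $r^{-\kappa(d+1)}$.

Work under $\PP_{p_2}$. Call $z\in\Z^2\times\{0\}^{d-2}$ \emph{good} if, for every
$v\in r\Z^d\cap\Lambda_L(Lz)$, the box $\Lambda_r(v)$ contains a slow vertex and the
translate by $v$ of the event of Lemma~\ref{lem:link} occurs. This has probability
$1-o(1)$ and depends only on $\Lambda_{4L}(Lz)$. Put $M=L^{24d+16}$. By \cite{LSS97}
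and standard facts on dense planar percolation, with probability $1-o(1)$ there is a
connected set of $c(M/L)^2$ good sites $z$ with $Lz\in\Lambda_{M/2}$.

On this event, $\Lambda_M$ has at least $c(M/L)^2$ hubs, any two of which are joined
by a chain of hubs whose steps satisfy $g_{\Lambda_M}\ge\exp(-s(r)\log^3r)$. Since
$\log\beta=\frac12s(r)\log^5r$, Lemma~\ref{lem:hub}(ii) shows that each step satisfies
$g_{\Lambda_M,\theta_2}\ge\delta^3$. The chains may be taken of length
$n\le|\Lambda_M|$. Then $\log n$ and $\log(1/\delta)$ are $O(\log r)$, while
$\log\beta\ge\frac12\log^7r$. So Lemma~\ref{lem:hub}(iii) applies, and all pairs of
these hubs satisfy $g_{\Lambda_M,\theta_3}\ge\delta^3$. Hence
\[
\|g_{\Lambda_M,\theta_3}\|\ge c(M/L)^2L^{-6d}\ge M^{7/4}.
\]
By Lemma~\ref{lem:LP}, $\|\chi_{\Lambda_M,\theta_4}\|\ge\exp(M^{3/2})$ with
probability $1-o(1)$. This contradicts Lemma~\ref{lem:order}.
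\end{proof}

\subsection{Proof of Items 1 and 2}

Set $L_n=\lceil\exp((1+\kappa/3)^n)\rceil$, $s_n=s(L_n)$ and $T_n=T(L_{n-1})$. For
large $n$ we have $20L_{n+1}\le L_{n-1}^{1+\kappa}$, so Proposition~\ref{prop:rare}
with $r=L_{n-1}$ applies to $\Lambda_{20L_{n+1}}$.

\begin{lemma}\label{lem:msa}
Let $n$ be large. Assume $\mathbf D_{L_n}(a,N)$, where
$s_{n-1}\log^6L_{n-1}\le\log N\le a$. Then $\mathbf D_{L_{n+1}}(a',N')$ holds for
every $N'\ge1$, with
\[
a'=\frac{L_{n+1}}{L_n+1}(a-2\log T_n)-(a+\log N')\log^5L_{n+1}.
\]
\end{lemma}

\begin{proof}
Write $\ell=L_n$ and $L=L_{n+1}$. Call $v$ \emph{regular} if
$g^N_{\Lambda_\ell(v)}(v,z)<e^{-a}$ for all $z\in\partial\Lambda_\ell(v)$. Recall that
$a\le C\ell$, $N\ge T_n^2$ and $T_n\ge\exp(\log^7L_{n-1})$. If $v$ is regular and
$\|\chi_U\|\le T_n$, then \eqref{eq:conv} gives
$g_{U\cap\Lambda_\ell(v)}(v,z)\le2e^{-a}$, and then
\begin{equation}\label{eq:factor}
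C\sum_{z\in\partial\Lambda_\ell(v)}\chi_{U\cap\Lambda_\ell(v)}(v,z)\le T_n^2e^{-a}.
\end{equation}

Consider the event that both of the following hold:
\begin{itemize}
\item there is $W$ with $|W|\le\log^4L$ such that $U=\Lambda_L\setminus W$ satisfies
$\|\chi_U\|\le T_n$;
\item of any two vertices of $\Lambda_L$ at distance more than $2\ell$, one is regular.
\end{itemize}
By Proposition~\ref{prop:rare}(ii) and independence, its complement has probability at
most $e^{-\log^3L_{n-1}}+|\Lambda_L|^2e^{-2\log^2\ell}$. This is less than
$e^{-\log^2L}$, because $(1+\kappa/3)^2<2$.

On this event, as long as $|u-v|>2\ell$, we may apply \eqref{eq:step} and
\eqref{eq:factor} at one of the endpoints of $g_U(u,v)$. Therefore
\[
g_U(u,v)\le\exp\Big(2a-\frac{a-2\log T_n}{\ell+1}\,|u-v|\Big).
\]
Lemma~\ref{lem:remove}(ii) now gives $g^{N'}_{\Lambda_L}(0,z)<e^{-a'}$ for all
$z\in\partial\Lambda_L$.
\end{proof}

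We improve the lower bound on the crossing cost in three steps.

\medskip\noindent\emph{Step 1: We have $\log s(r)\ge c\sqrt{\log r}$ for large $r$.}

\smallskip
Put $s=s(r)$ and $K=\log T(r)=s\log^5r$. The event appearing in $\mathbf D_r(s,e^s)$
has probability at least $e^{-\log^2r}$, so it meets the event of
Proposition~\ref{prop:rare}(ii). Fix an environment in both. Apply
Lemma~\ref{lem:remove}(i) in $\Lambda_r$, after adding $0$ and $z$ to $W$. The
resulting chain has at most $\log^4r+1$ steps, and $\prod_iq(w_{i-1},w_i)\ge e^{-K}$.
Its longest step gives $v,v'$ with
\[
|v-v'|\ge r/\log^5r,\qquad g_{\Lambda_r\setminus W}(v,v')\ge e^{-K}.
\]
Theorem~\ref{thm:det} for $V=\Lambda_r\setminus W$ yields
$r/\log^5r\le\exp(C\log^2K)$, which proves Step 1.

\medskip\noindent\emph{Step 2: We have $s_n\ge L_n^{1-o(1)}$.}

\smallskip
Call $n$ \emph{steep} if $s_n\ge2s_{n-1}\log^6L_{n-1}$. If only finitely many $n$ were
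steep, we would have $\log s_n=O(n^2)$, which contradicts Step 1. Let $n$ be large and
steep. By minimality of $s_n$, Lemma~\ref{lem:msa} applies with $a=\log N=s_n-1$. Take
$N'=e^{s_{n+1}}$. Since $\mathbf D_{L_{n+1}}(s_{n+1},N')$ fails, we must have
$a'<s_{n+1}$. This implies
\[
s_{n+1}\ge s_n\,\frac{L_{n+1}}{L_n\log^6L_{n+1}} .
\]
In particular, $n+1$ is steep. By induction, $s_n\ge L_ne^{-O(n^2)}=L_n^{1-o(1)}$.

\medskip\noindent\emph{Step 3: There is $\mu>0$ such that
$\mathbf D_{L_n}(\mu L_n,N_n)$ holds for large $n$, where
$N_n=\exp(L_n^{1-\kappa/5})$.}

\smallskip
Since $s_{n-1}\le CL_n^{1-\kappa/4}$, for large $n$ we have
$s_{n-1}\log^6L_{n-1}\le\log N_n$ and $T_n^2\le N_n$. Fix a large $n_0$, and set
\[
\mu_{n_0}=L_{n_0}^{-\kappa/20},\qquad\mu_{n+1}=\mu_n-L_n^{-\kappa/10}.
\]
Then $\mu_n\ge\mu:=\mu_{n_0}/2$ and $\mu_nL_n\ge\log N_n$ for all $n\ge n_0$. Step 2
gives $\mathbf D_{L_n}(\mu_nL_n,N_n)$ for $n=n_0$. If it holds for $n$,
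Lemma~\ref{lem:msa} applies with $N'=N_{n+1}$, and
\[
\frac{a'}{L_{n+1}}\ge\mu_n-\frac{1+\log N_n}{L_n}
-\frac{L_n+\log N_{n+1}}{L_{n+1}}\log^5L_{n+1}\ge\mu_{n+1}.
\]
Step 3 follows by induction.

\medskip
We can now conclude. Use Step 3, Proposition~\ref{prop:rare}(i) and the Borel--Cantelli
lemma. Almost surely, for all large $n$, we have
$\|\chi_{\Lambda_{20L_{n+1}}}\|\le T_n$, and every $v\in\Lambda_{10L_{n+1}}$ is regular
at scale $L_n$ for $a=\mu L_n$ and $N=N_n$. For these $v$, inequality
\eqref{eq:factor} gives
\begin{equation}\label{eq:final}
C\sum_{z\in\partial\Lambda_{L_n}(v)}\chi_{\Lambda_{L_n}(v)}(v,z)\le e^{-\mu L_n/2}.
\end{equation}
If $10L_n\le|x|<10L_{n+1}$, we may iterate \eqref{eq:step} at least $|x|/(2L_n)$ times.
Hence $g(0,x)\le e^{-\mu|x|/4}$ for all large $|x|$, which is Item 1.

For Item 2, apply \eqref{eq:SL} to $\Lambda_{L_n}\times\R$. For large $n$ we have
$\|\chi_{\Lambda_{L_n}}\|\le T_{n-1}\le N_{n-1}^{1/2}$. So \eqref{eq:gap} and
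\eqref{eq:final} give
\[
\sup_xG(0,x;t)\le e^{-2|t|/T_{n-1}}+e^{-\mu L_n/2}\le2e^{-\mu L_n/2}
\qquad\text{for }N_{n-1}\le|t|\le N_n .
\]
Since $\log N_n=o(L_n)$, the integral $A'=\int_\R\sup_xG(0,x;t)^{1/2}dt$ is almost
surely finite. As $G(0,x;t)\le g(0,x)$, we obtain $\chi(0,x)\le A'g(0,x)^{1/2}$, and
Item 2 follows from Item 1. This proves Theorem~\ref{thm:bits}, and with it
Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{MMHF00}
\small
\bibitem[ABF87]{ABF87} M.~Aizenman, D.~J. Barsky and R.~Fern\'andez. The phase
transition in a general class of Ising-type models is sharp.
\emph{J. Stat. Phys.} 47, 1987.

\bibitem[AG83]{AG83} M.~Aizenman and R.~Graham. On the renormalized coupling constant
and the susceptibility in $\phi^4_4$ field theory and the Ising model in four
dimensions. \emph{Nucl. Phys. B} 225, 1983.

\bibitem[AKN93]{AKN93} M.~Aizenman, A.~Klein and C.~M. Newman. Percolation methods for
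disordered quantum Ising models. In \emph{Phase Transitions: Mathematics, Physics,
Biology}. World Scientific, 1993.

\bibitem[BG09]{BG09} J.~E. Bj\"ornberg and G.~R. Grimmett. The phase transition of the
quantum Ising model is sharp. \emph{J. Stat. Phys.} 136, 2009.

\bibitem[Bj\"o13]{Bjo13} J.~E. Bj\"ornberg. Infrared bound and mean-field behaviour in
the quantum Ising model. \emph{Comm. Math. Phys.} 323, 2013.

\bibitem[BKK+92]{BKKKL92} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson and N.~Linial.
The influence of variables in product spaces. \emph{Israel J. Math.} 77, 1992.

\bibitem[CK91]{CK91} M.~Campanino and A.~Klein. Decay of two-point functions for
$(d+1)$-dimensional percolation, Ising and Potts models with $d$-dimensional disorder.
\emph{Comm. Math. Phys.} 135, 1991.

\bibitem[CKP91]{CKP91} M.~Campanino, A.~Klein and J.~F. Perez. Localization in the
ground state of the Ising model with a random transverse field.
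\emph{Comm. Math. Phys.} 135, 1991.

\bibitem[DSS23]{DSS23} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for
Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of
the phase transition for Bernoulli percolation and the Ising model.
\emph{Comm. Math. Phys.} 343, 2016. arXiv:1502.03050.

\bibitem[EH23]{EH23} P.~Easo and T.~Hutchcroft. The critical percolation probability is
local. Preprint, 2023.

\bibitem[FFS92]{FFS92} R.~Fern\'andez, J.~Fr\"ohlich and A.~D. Sokal. \emph{Random
Walks, Critical Phenomena, and Triviality in Quantum Field Theory}. Springer, 1992.

\bibitem[Fis92]{Fis92} D.~S. Fisher. Random transverse field Ising spin chains.
\emph{Phys. Rev. Lett.} 69, 1992.

\bibitem[GG06]{GG06} B.~T. Graham and G.~R. Grimmett. Influence and sharp-threshold
theorems for monotonic measures. \emph{Ann. Probab.} 34, 2006.

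\bibitem[GHS70]{GHS70} R.~B. Griffiths, C.~A. Hurst and S.~Sherman. Concavity of
magnetization of an Ising ferromagnet in a positive external field.
\emph{J. Math. Phys.} 11, 1970.

\bibitem[GJN16]{GJN16} G.~R. Grimmett, S.~Janson and J.~R. Norris. Influence in product
spaces. \emph{Adv. Appl. Probab.} 48A, 2016. arXiv:1207.1780.

\bibitem[Gri06]{Gri06} G.~R. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem[JLS26]{JLS26} J.~Jiang, S.~Lang and Y.~Sun. A connection inequality for the
random-cluster model. arXiv:2610.26419, 2026.

\bibitem[Kle94]{Kle94} A.~Klein. Extinction of contact and percolation processes in a
random environment. \emph{Ann. Probab.} 22, 1994.

\bibitem[KN24]{KN24} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem
to a conjectured inequality. Preprint, 2024.

\bibitem[Leb77]{Leb77} J.~L. Lebowitz. Coexistence of phases in Ising ferromagnets.
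\emph{J. Stat. Phys.} 16, 1977.

\bibitem[Lie80]{Lie80} E.~H. Lieb. A refinement of Simon's correlation inequality.
\emph{Comm. Math. Phys.} 77, 1980.

\bibitem[LP81]{LP81} J.~L. Lebowitz and C.-E. Pfister. Surface tension and phase
coexistence. \emph{Phys. Rev. Lett.} 46, 1981.

\bibitem[LSS97]{LSS97} T.~M. Liggett, R.~H. Schonmann and A.~M. Stacey. Domination by
product measures. \emph{Ann. Probab.} 25, 1997.

\bibitem[Mar96]{Mar96} K.~Marton. A measure concentration inequality for contracting
Markov chains. \emph{Geom. Funct. Anal.} 6, 1996.

\bibitem[MM77]{MM77} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and
boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.

\bibitem[MMHF00]{MMHF00} O.~Motrunich, S.-C. Mau, D.~A. Huse and D.~S. Fisher.
Infinite-randomness quantum Ising critical fixed points. \emph{Phys. Rev. B} 61, 2000.

\bibitem[MW68]{MW68} B.~M. McCoy and T.~T. Wu. Theory of a two-dimensional Ising model
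with random impurities. I. \emph{Phys. Rev.} 176, 1968.

\bibitem[Sev24]{Sev24} F.~Severo. Slab percolation for the Ising model revisited.
\emph{Electron. Commun. Probab.} 29, 2024.

\bibitem[Sim80]{Sim80} B.~Simon. Correlation inequalities and the decay of correlations
in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.
\end{thebibliography}
\end{document}
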